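# Newton divisors, large local systems and hyperbolicity in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if a normal projective variety over a finite field carries a semisimple $\ell$-adic local system with infinite monodromy on every curve, then all of its subvarieties are of general type. There is no restriction on the characteristic, the dimension or the singularities of the subvarieties. The proof goes through the divisor along which the Newton polygon of an $F$-isocrystal jumps: we show that this divisor is big, and that it forces the canonical class to be big. We give applications to Calabi–Yau families and to the exceptional locus of the Siegel variety.

## 1. Introduction

### 1.1. General picture

Fix two distinct primes $p$ and $\ell$. A local system on a variety over a finite field of characteristic $p$ determines a divisor with no counterpart over $\mathbb C$, namely the locus where the $p$-adic valuations of its Frobenius eigenvalues jump. We call it the *Newton divisor*. We show that it can do the work that curvature does in complex geometry:

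$$\text{large monodromy}\ \Longrightarrow\ \text{big Newton divisor}\ \Longrightarrow\ \text{big canonical class}.$$

### 1.2. History and motivation

**Over the complex numbers.** Varieties carrying a large local system with semisimple monodromy are of general type. This goes back to Zuo [Zuo] and was completed in [CCE] and [CDY]; see [BC] for variations of Hodge structure. It is a common source of the hyperbolicity of Shimura varieties and of many moduli spaces. The proofs use harmonic maps or Hodge metrics.

**In characteristic $p$.** These tools are unavailable, and Moret-Bailly's rational curves [MB] show that the Siegel variety $\mathcal A_{g,N}$ is not hyperbolic. Alexandre [Ale] proved that for $p\ge g^2+3g+1$, smooth subvarieties of codimension at most $g-1$ with normal crossing boundary are of log general type. He conjectured that for large $p$ the subvarieties not of log general type are confined to a closed exceptional locus, and he expected this locus to have codimension $g$. Cheng [Che] obtains rigidity and finiteness results for curves of generic $p$-rank at least $g-1$.

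For general local systems, the results we know of exclude particular bases. Tsuzuki [Tsu] showed that $F$-isocrystals on abelian varieties over finite fields have constant Newton polygon. Baudin, Patakfalvi and Zhang [BPZ] recently proved the same on smooth projective varieties with $\mu_{\max}(\Omega^1)\le0$, and deduced isotriviality theorems for families of $K$-trivial varieties. Our aim is to obtain the full conclusion of general type.

### 1.3. Our main result

Resolution of singularities is not known, so we test on all normal models.

**Definition.** Let $V$ be a variety over an algebraically closed field. Consider a normal projective variety $X$, a dense open subset $X^0$ and a proper birational morphism $X^0\to V$. Let $D$ be the reduced divisorial part of $X\smallsetminus X^0$. We say that $V$ is of *log general type* if $K_X+D$ is big for all such data. When $V$ is projective we say *general type*.

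**Theorem 1** (Theorem 6.4). *Let $S$ be a normal, geometrically integral projective variety over a finite field $\mathbb F$. Let $\mathcal L$ be a semisimple lisse $\overline{\mathbb Q}_\ell$-sheaf on $S$. Assume that $\mathcal L$ is large, meaning that its pullback along every nonconstant map from a smooth projective curve over $\overline{\mathbb F}$ has infinite monodromy. Then every closed subvariety of $S_{\overline{\mathbb F}}$ is of general type.*

**Remark.**

1. Semisimplicity is needed: the universal unipotent local system makes abelian varieties counterexamples.
2. For general $\mathcal L$ we use the existence of crystalline companions, for which the reference is Kedlaya's preprint [Ked2]. It is not needed when $\mathcal L$ is the cohomology of a smooth projective family, nor for Theorems 2, 3 and 4.
3. Over $\mathbb C$, infinite monodromy on the curves through a very general point suffices to make $S$ itself of general type. We do not prove this stronger form. Theorem 3 reduces it to the bigness of the Newton divisor.

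### 1.4. Positivity of the Newton divisor

To every lattice $M$ in the generic fibre of an $F$-isocrystal $(E,\phi)$ we attach a divisor class $\lambda(M)$, the determinant of $M/\phi M$. It is the analogue of the Griffiths line bundle. For $F$-zips, that bundle is known to be nef when $p$ is large relative to the type [Gol]. We show that $\lambda(M)$ is nef for every $p$, and we compare it with the Newton divisor.

**Theorem 2** (Theorem 3.7). *If the Newton polygon of an $F$-isocrystal on a normal projective variety is nonconstant on every curve, then its Newton divisor is big.*

### 1.5. From positivity to hyperbolicity

Let $X^0\subset X$ and $D$ be as in the definition above. We call $(X,X^0)$ *large at a point* if there are a smooth closed point $x\in X^0$ and a profinite quotient $\Gamma$ of $\pi_1(X^0)$ with two properties:

- $\Gamma$ is tamely ramified at the generic points of $D$;
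- for every closed curve $C\subset X^0$ through $x$, the fundamental group of the normalization of $C$ has infinite image in $\Gamma$.

**Theorem 3** (Theorem 6.1). *Over any algebraically closed field of characteristic $p$, assume that $(X,X^0)$ is large at a point and that $(X,D)$ carries a logarithmic $F$-isocrystal with big Newton divisor. Then $K_X+D$ is big.*

The proof has the same two steps as that of Viehweg's conjecture over $\mathbb C$. We first construct a big sheaf of differentials, as in [VZ]. We then deduce that $K_X+D$ is big, as in [CP]. Both steps need different arguments here. The first uses Frobenius descent of lattices, and the second uses Wronskians on étale covers.

### 1.6. Applications

Theorem 3 gives a Viehweg-type theorem for Calabi–Yau families of finite height with big Hodge bundle (Corollary 6.6). It also answers the question raised in [Ale].

**Theorem 4** (Theorem 6.7). *Let $g\ge2$, and let $N\ge 3$ be prime to $p$. Every closed subvariety of $\mathcal A_{g,N}$ of generic $p$-rank at least $g-1$ is of log general type.*

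Together with the known rational curves, this identifies the exceptional locus for every $p$. It is the locus of $p$-rank at most $g-2$, which has codimension $2$.

### 1.7. Organization of the paper

Section 2 fixes conventions. Section 3 studies the classes $\lambda(M)$. Section 4 constructs differentials from an $F$-isocrystal. Section 5, which does not involve isocrystals, passes from differentials to the canonical class. Section 6 proves the hyperbolicity theorems.

## 2. Recollections

The field $k$ is algebraically closed of characteristic $p$, and varieties are integral. An open subset is *big* if its complement has codimension at least $2$.

### 2.1. Divisor classes

Let $X$ be normal and projective of dimension $d$. A class in $\mathrm{Cl}(X)_{\mathbb Q}$ is *big* if it is the sum of an ample class and an effective class. It is *pseudo-effective* if its sum with every ample class is effective. We write $\alpha\succeq\beta$ when $\alpha-\beta$ is pseudo-effective. We use the following standard facts.

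- The sum of a big class and a pseudo-effective class is big.
- Pseudo-effectivity is preserved by limits in a finite-dimensional space of classes.
- Pushforward by a generically finite surjective morphism preserves bigness and pseudo-effectivity.
- A pseudo-effective class has nonnegative intersection with $d-1$ nef Cartier classes.
- A nef class with positive top self-intersection is big.

By the third fact, to prove log general type we may replace $X$ by any model dominating it.

### 2.2. Perfect $F$-isocrystals

Fix a power $q$ of $p$. Let $F$ be the absolute $q$-Frobenius and $\sigma$ its lift to Witt vectors. A *perfect $F$-isocrystal* $E$ of rank $n$ on a variety $U$ is given, on an affine open cover of $U^{\rm perf}$ by schemes $\operatorname{Spec}R$, by compatible projective $W(R)[1/p]$-modules of rank $n$ with a bijective $\sigma$-linear map $\phi$. These objects pull back along arbitrary morphisms.

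After replacing $(\phi,q)$ by $(\phi^{n!},q^{n!})$, we always assume that the slopes at all points are integers. The Newton polygon rises under specialization and has constant endpoints. The set where it differs from the generic polygon is closed; this is [Kat, 2.3.1], applied on a model given by Lemma 3.1 below. We call this set the *Newton locus*.

If $U$ is a big open subset of a normal projective variety $X$, the *Newton divisor* $\Delta$ is the sum of the closures of the codimension one components of the Newton locus.

A vector bundle on $U^{\rm perf}$ descends to $U$ after Frobenius pullback. It therefore has a class $c_1\in\operatorname{Pic}(U)_{\mathbb Q}$, and $F^*$ multiplies this class by $q$.

### 2.3. Logarithmic $F$-isocrystals

Let $X$ be normal and projective and $D$ a reduced divisor. A *logarithmic $F$-isocrystal on $(X,D)$* is a locally free convergent log isocrystal with a $q$-Frobenius structure, defined on a big open subset $U$ on which $X$ and $D$ are smooth. We need only its local description.

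A *chart* is an affine open subset $\operatorname{Spec}\bar R\subset U$ with étale coordinates $t_1,\dots,t_d$, on which $D$ is empty or is given by $t_1=0$. It has a $p$-adically complete lift $R$ over $W(k)$, with the Frobenius lift $\sigma(t_i)=t_i^q$.

On a chart, $E$ is a finite projective $R[1/p]$-module. It carries an integrable connection with logarithmic poles along $D$, and a horizontal $\sigma$-linear map $\phi$ whose linearization is bijective. Its pullbacks along two homomorphisms congruent modulo $p$ are identified by the (logarithmic) Taylor series of the connection. The maps $R\to W(\bar R^{\rm perf})$, $t_i\mapsto[t_i]$, therefore turn $E$ into a perfect $F$-isocrystal on $U$.

## 3. Positivity of lattices

Let $X$ be a normal projective variety with function field $K$. Let $E$ be a perfect $F$-isocrystal of rank $n$ on a big open subset $U$. A *model* is a normal variety that is projective and birational over $U$.

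### 3.1. Lattices and determinants

A *lattice* is a finitely generated $W(K^{\rm perf})$-submodule $M$ spanning the generic fibre of $E$. A sublattice $M'$ is *adjacent* if $pM\subset M'\subset M$.

We say that $M$ *extends* to a model if it is, locally on that model, the generic fibre of a finite projective $W(R)$-module $\mathcal M$ with $\mathcal M[1/p]=E$. Since $W(R)[1/p]\cap W(K^{\rm perf})=W(R)$, we then have $\mathcal M=E\cap M$. Thus extensions are unique, glue, and respect inclusions. We write $\overline{\mathcal M}=\mathcal M/p\mathcal M$.

**Lemma 3.1.** *Given finitely many lattices, there is a model to which they all extend, and on which $\mathcal M/\mathcal M'$ is a vector bundle for each adjacent pair among them.*

*Proof.* Suppose that $M$ extends and that $M'\subset M$ is adjacent. By properness of the Grassmannian, $M'/pM$ extends to a subbundle of $\overline{\mathcal M}$ on a higher model. Locally we can write $\mathcal M=\mathcal M_1\oplus\mathcal M_2$ with $\mathcal M_1$ lifting this subbundle. Then $\mathcal M_1\oplus p\mathcal M_2$ extends $M'$. Every lattice is reached from some $p^{-c}M$ in finitely many such steps.

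It remains to extend one lattice $M$. This is a local question, because finitely many local models are dominated by a global one. Locally, choose $E'$ with $E\oplus E'$ free, and a lattice $M'$ in $E'$. The standard lattice of $E\oplus E'$ extends, so $M\oplus M'$ extends by the first paragraph. The projector onto $E$ preserves $(E\oplus E')\cap(M\oplus M')$, and its image extends $M$. ∎

The next lemma is an elementary case of the determinant construction of [BS]. All classes live in $\operatorname{Pic}_{\mathbb Q}$ of a sufficiently high model. A model is an isomorphism over a big open subset, so they also define classes in $\mathrm{Cl}(X)_{\mathbb Q}$.

**Lemma 3.2.** *There are unique classes $[M:M']$ satisfying $[M:M'']=[M:M']+[M':M'']$, with $[M:M']=c_1(\mathcal M/\mathcal M')$ for adjacent pairs. Moreover:*

1. *$[\phi M:\phi M']=q[M:M']$;*
2. *$[M:pM]=0$;*
3. *$[\wedge^iM:\wedge^iM']=\binom{n-2}{i-1}[M:M']$ for $1\le i\le n-1$;*
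4. *$[M+N:M]-[N:M\cap N]$ is effective.*

*Proof.* For $M'\subset M$, add up the classes along a composition series. If $N_1\ne N_2$ are maximal sublattices of $M$, then $N=N_1\cap N_2$ contains $pM$, and both chains $M\supset N_i\supset N$ give $c_1(\mathcal M/\mathcal N)$. The Jordan–Hölder induction shows that the sum does not depend on the series. For arbitrary pairs, use a common sublattice.

(1) The map $\phi$ identifies $\sigma^*\mathcal M$ with the extension of $\phi M$.

(2) We have $\det\phi M=p^a\det M$ for some $a$. Hence $F^*\det\overline{\mathcal M}\simeq\det\overline{\mathcal M}$, and $c_1(\overline{\mathcal M})=0$.

(3) We may assume that $\mathcal Q=\mathcal M/\mathcal M'$ is a line bundle. Put $\mathcal S=\ker(\overline{\mathcal M}\to\mathcal Q)$. Then $\wedge^i\mathcal M/\wedge^i\mathcal M'\simeq\wedge^{i-1}\mathcal S\otimes\mathcal Q$, and $c_1(\mathcal S)=-c_1(\mathcal Q)$ by (2). The class is therefore $\left(\binom{n-1}{i-1}-\binom{n-2}{i-2}\right)c_1(\mathcal Q)$.

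(4) Adding $M$ to a composition series from $M\cap N$ to $N$ gives one from $M$ to $M+N$. The inclusions induce nonzero maps between the corresponding line bundles. ∎

### 3.2. The Griffiths class

The *Griffiths class* of a lattice is $\lambda(M)=[M:\phi M]$. It does not change when $\phi$ is multiplied by a power of $p$. Lemma 3.2 gives

$$\lambda(\phi M)=q\,\lambda(M),\qquad \lambda(M')=\lambda(M)+(q-1)[M:M'].\tag{3.1}$$

**Proposition 3.3.** *Let $M$ and $N$ be lattices.*

1. *The class $\lambda(M)$ is pseudo-effective on $X$.*
2. *We have $\lambda(M+N)\preceq\lambda(M)+\lambda(N)$.*
3. *If $U=X$, then $\lambda(M)$ is nef on a suitable model $X'$. Its restriction to the normalization of any subvariety of $X'$ is a Griffiths class.*

*Proof.* (1) Scale $\phi$ so that $p^wM\subset\phi M\subset M$ for some $w$. Choose an ample divisor $H$ such that $\overline{\mathcal M}(H)$ is generically generated by sections defined on a big open subset.

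For $m\ge1$, the lattices $M_j=\phi^mM+p^jM$, with $0\le j\le wm$, form an adjacent chain from $M$ to $\phi^mM$. Multiplication by $p^j$ gives a generically surjective map $\overline{\mathcal M}\to\mathcal M_j/\mathcal M_{j+1}$. So $[M_j:M_{j+1}]+nH$ is effective. Summing over $j$, we find that

$$\frac{q^m-1}{q-1}\,\lambda(M)+nwm\,H$$

is effective. Divide by $q^m$ and let $m\to\infty$.

(2) By (3.1) and Lemma 3.2(4), the class $\lambda(M)+\lambda(N)-\lambda(M+N)-\lambda(M\cap N)$ is effective. Now apply (1) to $M\cap N$.

(3) Choose $X'$ by Lemma 3.1 for an adjacent chain from $M$ to $\phi M$. The quotients are vector bundles, so the chain restricts to a chain of the same kind on every subvariety. This gives the second assertion. Applying (1) to curves gives the first. ∎

### 3.3. Hasse divisors

**Lemma 3.4.** *Suppose that the smallest generic slope is $0$ and that $\phi N\subset N$. Let $N'\subset N$ be the preimage of the part of $N/pN$ on which $\phi$ is nilpotent. On a suitable model, $-(q-1)[N:N']$ is the class of an effective $\mathbb Q$-divisor $\mathrm{Ha}(N)$. Its support is the locus where the multiplicity of the slope $0$ drops.*

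*Proof.* Put $\mathcal Q=\mathcal N/\mathcal N'$. The map $F^*\mathcal Q\to\mathcal Q$ induced by $\phi$ is generically bijective. Let $\mathrm{Ha}(N)$ be the divisor of its determinant, which is a section of $(\det\mathcal Q)^{1-q}$.

At each point, the multiplicity of the slope $0$ is the stable rank of $\phi$ on the fibre of $\overline{\mathcal N}$. Since $\phi$ is nilpotent on $\mathcal N'/p\mathcal N$, this is also its stable rank on the fibre of $\mathcal Q$. ∎

**Proposition 3.5.** *Let $P$ be a component of $\Delta$ and let $M$ be a lattice. Then $\lambda(M)\succeq\varepsilon P$ for some $\varepsilon>0$.*

*Proof.* For some $1\le i\le n-1$, the smallest slope of $\wedge^iE$ at the generic point of $P$ exceeds its smallest generic slope. Normalize the Frobenius of $\wedge^iE$ so that the latter is $0$. Put $r=\binom ni$ and $M_1=\wedge^iM$.

The generic slopes are nonnegative, so $N=\sum_{j\ge0}\phi^jM_1$ is a $\phi$-stable lattice. As in [Kat, §1.4], the first $r$ terms suffice. Indeed, the images of the partial sums in $N/pN$ increase, and they are stationary as soon as two consecutive ones agree. Nakayama's lemma then gives $N=\sum_{j<r}\phi^jM_1$.

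Proposition 3.3(2), formula (3.1) and Lemma 3.2(3) give the first inequality below. Lemma 3.4 and Proposition 3.3(1) give the rest:

$$\frac{q^r-1}{q-1}\binom{n-2}{i-1}\lambda(M)\ \succeq\ \lambda(N)=\lambda(N')+\mathrm{Ha}(N)\ \succeq\ \big(\operatorname{ord}_P\mathrm{Ha}(N)\big)\,P.\tag{3.2}$$

The last coefficient is positive by Lemma 3.4. ∎

Call a lattice *split* if $M=\bigoplus_aM_a$ with $\phi M_a=p^aM_a$. Split lattices exist, by the slope decomposition over the perfect field $K^{\rm perf}$.

**Proposition 3.6.** *If $M$ is split, then $\lambda(M)$ is represented on $X$ by an effective $\mathbb Q$-divisor supported on $\Delta$.*

*Proof.* For a split lattice $N$ and an integer $j$, put $N^{(j)}=pN_{\le j}\oplus N_{>j}$. This lattice is again split. Suppose that $m=\operatorname{rk}N_{\le j}$ is positive.

Apply Lemma 3.4 to $\wedge^mN$, with Frobenius normalized to have smallest generic slope $0$. The quotient $\mathcal Q$ in that lemma is $\det(\mathcal N/\mathcal N^{(j)})$, because both are locally free quotients of $\wedge^m\overline{\mathcal N}$ with the same generic kernel. Hence $-[N:N^{(j)}]$ is represented by an effective divisor supported on the Newton locus.

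Let $a_0$ and $w$ be the smallest and largest generic slopes. Applying the operations $N\mapsto N^{(j)}$ for $j=a_0,\dots,w-1$ transforms $\phi M=\bigoplus p^aM_a$ into $p^wM$. Finally, $\lambda(M)=-[\phi M:p^wM]$ by Lemma 3.2(2). ∎

### 3.4. Bigness of the Newton divisor

**Theorem 3.7.** *Let $f:Y\to V$ be a morphism of projective varieties that is generically finite onto its image, with $Y$ normal of dimension $d\ge1$. Let $E$ be a perfect $F$-isocrystal on $Y$ whose Newton polygon is nonconstant on every curve not contracted by $f$. Then $\lambda(M)^d>0$ for every lattice $M$, and the Newton divisor of $Y$ is big.*

*Proof.* We use induction on $d$. Take a model $Y'$ as in Proposition 3.3(3).

Intersect the pullbacks of $d-1$ general very ample divisors on $V$. The resulting curve has a component that is not contracted, so it meets the Newton locus of $Y'$. It avoids those components of the Newton locus whose image in $V$ has dimension at most $d-2$. Hence the Newton locus has a divisorial component $P$ that is generically finite onto its image.

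By induction, $\lambda(M)^{d-1}\cdot P>0$; for $d=1$ this is trivial. Since $\lambda(M)$ is nef, Proposition 3.5 applied on $Y'$ gives

$$\lambda(M)^d\ge\varepsilon\,\lambda(M)^{d-1}\cdot P>0.$$

Thus $\lambda(M)$ is big. For the last assertion, take $M$ split and apply Proposition 3.6. ∎

## 4. Differentials attached to an $F$-isocrystal

Let $E$ be a logarithmic $F$-isocrystal of rank $n$ on $(X,D)$. We write $\Omega=\Omega^1_X(\log D)$ and $T_m=(\operatorname{Sym}^m\Omega)^\vee$, both on a big open subset.

The idea is the following. A lattice stable under differential operators of order $q^e$ is an $e$-fold Frobenius pullback, so its Griffiths class is at least of size $q^e\Delta$. On the other hand, such a lattice can be reached from a fixed one in $O(e)$ steps, each governed by the symbol of a differential operator.

### 4.1. Lattices of higher level

Let $P$ be a prime divisor of $X$, and choose a chart containing its generic point. Let $B$ and $A$ be the $p$-adic completions of the localizations of $R$ at the generic points of $P$ and of $X$. Thus $B\subset A$, $B/p=\mathcal O_{X,P}$ and $A/p=K$. We obtain modules $E_B\subset E_A$.

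An $A$-lattice $\Lambda\subset E_A$ gives a lattice in the sense of Section 3 by extension of scalars. We denote it by the same letter. We write $\phi\Lambda$ for the $A$-span of the image of $\Lambda$.

The differential operators of order at most $m$ form the module $\mathcal D_m=\bigoplus_{|\nu|\le m}A\,\partial^{[\nu]}$. They act on $E_A$ through $\nabla^{[\nu]}=\nabla^\nu/\nu!$. We say that $\Lambda$ has *level $m$* if $\mathcal D_m\Lambda\subset\Lambda$. The $t_i$ are units in $A$, and the operators $\theta_i=t_i\nabla_i$ satisfy

$$\tbinom{\theta_i}{j}=t_i^j\,\nabla_i^{[j]},\qquad\theta_i\phi=q\,\phi\,\theta_i.$$

**Lemma 4.1.** *Lattices of level $p$ correspond canonically in any two charts. The correspondence respects levels, reductions modulo $p$, symbols of differential operators, and the associated lattices over $W(K^{\rm perf})$.*

*Proof.* An isomorphism between the rings $A$ of two charts, lifting the identity of $K$, transports connections and differential operators. Two such isomorphisms, or two embeddings in $W(K^{\rm perf})$, are compared by a Taylor series $\sum_\nu(pa)^\nu\nabla^{[\nu]}$.

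If $\Lambda$ has level $p$, then $\lfloor j/p\rfloor!\,\nabla_i^{[j]}$ preserves $\Lambda$. So the $\nu$-th term of the series maps $\Lambda$ into $p^{\lceil|\nu|/2\rceil}\Lambda$. The series therefore preserves the lattice and is the identity modulo $p$. ∎

The next lemma is a form of Berthelot's Frobenius descent [Ber]. We include a direct proof.

**Lemma 4.2.** *Let $Q=q^e$ with $e\ge1$.*

1. *There is a lattice of level $1$. If $N$ has level $1$, then $\phi^eN$ has level $Q$.*
2. *If $\Lambda$ has level $Q$, then $\Lambda=\phi^e\Lambda'$ for some $A$-lattice $\Lambda'$.*

*Proof.* (1) Any lattice $N_0$ satisfies $\theta_iN_0\subset p^{-c}N_0$ for some $c$. Hence $\phi^cN_0$ has level $1$. For the second assertion, we have $\binom{\theta_i}{j}\phi^e=\phi^e\binom{Q\theta_i}{j}$, and $\binom{Qy}{j}\in\mathbb Z_p[y]$ for $j\le Q$. Conclude by the Leibniz rule.

(2) Let $E'$ be the set-theoretic image of $\phi^e$ in $E_A$. Then

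$$E_A=\bigoplus_{0\le\alpha_i<Q}t^\alpha E'.$$

Identify each summand with $E_A$. On the summand indexed by $\alpha$, the operator $\theta_i$ becomes $\alpha_i+Q\theta_i$.

The operator $u_i=\binom{\theta_i-1}{Q-1}$ is an integral combination of the $\binom{\theta_i}{j}$ with $j<Q$, so it preserves $\Lambda$. For $0\le a<Q$, the polynomial

$$\binom{a-1+Qy}{Q-1}=\prod_{j=1}^{Q-1}\frac{a-j+Qy}{j}$$

lies in $\mathbb Z_p[y]$. It is congruent to $1$ modulo $p$ if $a=0$. If $a\ne0$, it is a multiple of $Qy\big/\big(a\binom{Q-1}{a}\big)$, and hence is divisible by $p$.

Evaluating on a lattice of level $1$, we see that $u_i^{p^m}$ converges $p$-adically to the projector onto the summands with $\alpha_i=0$. So $\Lambda$ is stable under the projector onto $E'$, and under its conjugates by the units $t^\alpha$. It follows that $\Lambda=\bigoplus_\alpha t^\alpha(\Lambda\cap E')$. Take for $\Lambda'$ the preimage of $\Lambda$ under $\phi^e$. ∎

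For every $A$-lattice $\Lambda$, the module $\Lambda_B=E_B\cap\Lambda$ is free over $B$. This follows from the proof of Lemma 3.1, where no modification is needed because $B/p$ is a discrete valuation ring. By uniqueness of extensions, the base change of $\Lambda_B$ to $W(\mathcal O_{X,P}^{\rm perf})$ is the extension of $\Lambda$ at $P$.

**Proposition 4.3.** *There is $\varepsilon>0$ such that $\lambda(\Lambda)\succeq\varepsilon q^e\Delta$ for every $e\ge1$ and every lattice $\Lambda$ of level $q^e$.*

*Proof.* Let $P$ be a component of $\Delta$. By Lemma 4.1 we may work in a chart at $P$. There $\Lambda=\phi^e\Lambda'$ for an $A$-lattice $\Lambda'$, and $\lambda(\Lambda)=q^e\lambda(\Lambda')$.

Run the proof of Proposition 3.5 with $M=\Lambda'$. The lattice $N$ built there, of rank $r$, is defined over $A$. The linearization $F^{r*}(N_B/p)\to N_B/p$ of $\phi^r$ is defined over $\mathcal O_{X,P}$, and its kernel is the pullback by $F^r$ of the nilpotent part. Hence $F^{r*}\mathcal Q$ and its Frobenius are defined over $\mathcal O_{X,P}$.

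Thus $q^r\operatorname{ord}_P\mathrm{Ha}(N)$ is a positive integer. By (3.2), we get $\lambda(\Lambda')\succeq\varepsilon_0P$ with $\varepsilon_0$ depending only on $n$ and $q$. Now average over the components of $\Delta$. ∎

### 4.2. A big sheaf of differentials

**Theorem 4.4.** *If $\Delta$ is big, then on a big open subset of $X$ there is a nonzero map*

$$\mathcal B\longrightarrow\operatorname{Sym}^{m_1}\Omega\otimes\dots\otimes\operatorname{Sym}^{m_r}\Omega,$$

*where $\mathcal B$ is a line bundle whose class on $X$ is big, and $r,m_1,\dots,m_r\ge1$.*

*Proof.* Fix a lattice $M$ of level $p$, and scale $\phi$ so that $p^wM\subset\phi M\subset M$. Fix an ample divisor $H$ such that $\overline{\mathcal M}(H)$ is generically generated by sections. All bundles below live on perfections of big open subsets, which we shrink freely.

*Step 1: controlled bundles.* Call a bundle *controlled* if it has a filtration by subbundles in which each graded piece receives a generically surjective map from some $\mathcal T(-H)$. Here $\mathcal T$ is a tensor product, possibly empty, of bundles $T_m$.

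The bundle $\overline{\mathcal M}$ is controlled. The property is stable under extensions and under tensoring with $T_m$. It also passes to the target of a generically surjective map, by saturating the images of the filtration. If $\mathcal G$ is controlled of rank $b$, taking exterior powers of the graded pieces gives a nonzero map

$$\mathcal T(-bH)\longrightarrow\det\mathcal G\tag{4.1}$$

for some such $\mathcal T$.

*Step 2: enlarging a lattice.* Let $Q=q^e$. Suppose that $\Lambda$ has level $p$ but not level $Q$, and that its reduction is controlled. Let $m\le Q$ be minimal with $\mathcal D_m\Lambda\not\subset\Lambda$. Let $a\ge0$ be maximal with $p^a\mathcal D_m\Lambda\not\subset\Lambda$. Put

$$\Lambda^+=\Lambda+p^a\mathcal D_m\Lambda.$$

Then $p\Lambda^+\subset\Lambda\subsetneq\Lambda^+$. The lattice $\Lambda^+$ has level $p$, by the Leibniz rule and because the $\nabla^{[\nu]}$ commute. It is contained in every lattice of level $Q$ that contains $\Lambda$.

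By minimality of $m$, the class of $p^a\delta x$ modulo $\Lambda$ depends only on the symbol of $\delta\in\mathcal D_m$, and it is $A$-linear in $x\in\Lambda$. We obtain a surjection of $K$-vector spaces

$$T_m\otimes\Lambda/p\Lambda\longrightarrow\Lambda^+/\Lambda,$$

which is independent of the chart by Lemma 4.1.

This map is regular at every prime divisor $P$. Indeed, in a chart at $P$, the logarithmic differential operators of order at most $m$ preserve $E_B$. Their products with $p^a$ therefore send $\Lambda_B$ into $E_B\cap\Lambda^+=\Lambda_B^+$. Their symbols span the stalk of $T_m$ at $P$.

So the bundle defined by $\Lambda^+/\Lambda$ is controlled. The reduction of $\Lambda^+$ is an extension of this bundle by a quotient of the reduction of $\Lambda$, and is controlled too.

*Step 3: counting.* By Lemma 4.2(1), the lattice $p^{-we}\phi^eM$ has level $Q$. It lies between $M$ and $p^{-we}M$. Iterating Step 2 from $M$, we therefore reach a lattice $\Lambda_e$ of level $Q$ such that $\Lambda_e/M$ has length $b\le nwe$.

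The direct sum $\mathcal G$ of the successive quotients is controlled, of rank $b$ and class $[\Lambda_e:M]$. By (4.1), the line bundle $\mathcal B=(\det\mathcal G)^{-1}(-bH)$ maps nontrivially to some $\mathcal T^\vee$. By (3.1) and Proposition 4.3,

$$c_1(\mathcal B)=\frac{\lambda(\Lambda_e)-\lambda(M)}{q-1}-bH\ \succeq\ \frac{\varepsilon q^e\Delta-\lambda(M)}{q-1}-nwe\,H.$$

This class is big for large $e$. In particular, the tensor product $\mathcal T$ is not empty.

Finally, after pullback by some $F^c$, the line bundle and the map descend from the perfection to a big open subset of $X$. We conclude using the inclusions $F^{c*}\operatorname{Sym}^m\Omega\subset\operatorname{Sym}^{q^cm}\Omega$. ∎

## 5. From differentials to the canonical class

Let $(X,X^0)$ be large at a point, with $x$ and $\Gamma$ as in §1.5, and put $d=\dim X$. Let $\pi_i:X_i\to X$ be the normalizations of $X$ in the covers given by the finite quotients of $\Gamma$. Choose compatible points $x_i$ above $x$.

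By tameness, the logarithmic cotangent bundle of $X_i$ is $\pi_i^*\Omega$ in codimension one. In particular, $\omega_{X_i}$ is contained in the reflexive pullback of $\omega_X(D)$, with equality over $X^0$.

### 5.1. Separation of jets

**Lemma 5.1.** *There are an ample divisor $L$ on $X$ and an open neighbourhood $X^1\subset X^0$ of $x$ such that, for every $i$ and every closed point $y\in X^1$, the sections of $\pi_i^*L$ restrict onto the fibre $\pi_i^{-1}(y)$ surjectively.*

*Proof.* We use Keeler's argument [Kee]. Let $H$ be very ample on $X$. For large $e$, the sheaf

$$(\pi_{i*}F^e_*\omega_{X_i})\big((d+1)H\big)=F^e_*\Big((\pi_{i*}\omega_{X_i})\big(q^e(d+1)H\big)\Big)$$

is $0$-regular by Serre vanishing. Hence it is globally generated. The trace $F^e_*\omega_{X_i}\to\omega_{X_i}$ is surjective on the smooth locus. So $(\pi_{i*}\omega_{X_i})((d+1)H)$ is generated by its global sections at every smooth point of $X^0$.

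Now choose an ample divisor $L$ and a map $\omega_X(D+(d+1)H)\to\mathcal O(L)$ that is an isomorphism at $x$. Let $X^1$ be the smooth open subset of $X^0$ where it is an isomorphism. ∎

Over $\mathbb C$, unboundedness of Seshadri constants in étale towers is due to Di Cerbo and Di Cerbo [DD]. Here is the form we need.

**Proposition 5.2.** *For every $\nu\ge1$ there is an index $i$ such that, for all large $m$, the sections of $\pi_i^*(mL)$ generate $\mathcal O_{X_i,x_i}/\mathfrak m_{x_i}^{m\nu}$ as a $k$-vector space.*

*Proof.* Consider the sections of $\pi_i^*L$ that vanish to order greater than $\nu$ at $x_i$. They generate an ideal $\mathfrak b_i$ in $\widehat{\mathcal O}_{X_i,x_i}=\widehat{\mathcal O}_{X,x}$. These ideals increase along the tower. Choose $i$ such that $\mathfrak b_j=\mathfrak b_i$ for all $j\ge i$.

We claim that $x_i$ is an isolated common zero of these sections. Otherwise they all vanish on a curve $C\subset X_i$ through $x_i$. For $j\ge i$, let $C_j$ be a component of the preimage of $C$ that passes through $x_j$.

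Since $\mathfrak b_j=\mathfrak b_i$, every section of $\pi_j^*L$ of order greater than $\nu$ at $x_j$ vanishes on $C_j$. The restriction of $H^0(X_j,\pi_j^*L)$ to $C_j$ therefore has rank at most $\binom{\nu+d}{d}$. By Lemma 5.1, applied at the image of a general point of $C$, this rank is at least $\deg(C_j/C)$. These degrees are unbounded by largeness, which is a contradiction.

Let $G$ be the exceptional divisor of the blow-up of $X_i$ at $x_i$. The claim shows that $\pi_i^*L-(\nu+1)G$ is nef. Since $\pi_i^*L-\delta G$ is ample for small $\delta>0$, the divisor $\pi_i^*L-\nu G$ is ample. Serre vanishing gives $H^1(X_i,\mathfrak m_{x_i}^{m\nu}\otimes\pi_i^*\mathcal O(mL))=0$ for large $m$. ∎

### 5.2. Wronskians

**Theorem 5.3.** *Assume that $(X,X^0)$ is large at a point. Let $\mathcal B\to\bigotimes_{a=1}^r\operatorname{Sym}^{m_a}\Omega$ be a nonzero map from a line bundle on a big open subset, with $r,m_a\ge1$. Put $\tau=\prod_a(m_a+1)^{-d}$. Then*

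$$\frac{\sum_a(m_a+1)-\tau r}{d+1}\,(K_X+D)\ \succeq\ \tau\,c_1(\mathcal B).$$

*In particular, if $\mathcal B$ is big then so is $K_X+D$.*

*Proof.* Fix $\nu$, and take $X_i$ as in Proposition 5.2. We work on a big open subset of $X_i$ where the variety and its boundary are smooth, and we omit $\pi_i^*$ from the notation. Write $\kappa=K_X+D$.

Let $\mathcal P$ be the algebra of logarithmic principal parts and $I$ its augmentation ideal. Locally $\mathcal P=\mathcal O[[\xi_1,\dots,\xi_d]]$. The second projection sends $t_j$ to $t_j+\xi_j$, except that it sends a boundary coordinate $t_1$ to $t_1(1+\xi_1)$. We have $I^j/I^{j+1}=\operatorname{Sym}^j\Omega$.

Let $J_s=\mathcal P/I^s\otimes\mathcal O(mL)$ be the bundle of logarithmic jets of order less than $s$. Its filtration by the powers of $I$ gives

$$\operatorname{rk}J_s=\binom{s+d-1}{d},\qquad\frac{c_1(J_s)}{\operatorname{rk}J_s}=mL+\frac{s-1}{d+1}\,\kappa.\tag{5.1}$$

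For $Q=q^e$, the rule $f\otimes h\mapsto f^Qh$ defines a map

$$F^{e*}(\operatorname{Sym}^j\Omega)\otimes J_Q\longrightarrow J_{(j+1)Q}.$$

It is well defined because the $Q$-th power is additive and sends $I^{j+1}$ into $I^{(j+1)Q}$. It is injective because the monomials $\xi^{Q\alpha+\beta}$, with $|\alpha|=j$ and $|\beta|<Q$, are distinct and have degree less than $(j+1)Q$. Taking tensor products, we obtain an injection

$$\mathcal V'=\mathcal B^{Q}\otimes J_Q^{\otimes r}\ \hookrightarrow\ \mathcal V=\bigotimes_aJ_{(m_a+1)Q}.$$

Put $\delta=\max_a(m_a+1)/\nu$ and $m=\lceil\delta Q\rceil$. For large $Q$, Proposition 5.2 shows that $\mathcal V$ is generically generated by global sections. The same then holds for $\mathcal V/\mathcal V'$, so $c_1(\mathcal V)-c_1(\mathcal V')$ is effective.

Push this class forward to $X$, divide by $Q\cdot\operatorname{rk}\mathcal V\cdot\deg\pi_i$, and let $Q\to\infty$. The ratio $\operatorname{rk}\mathcal V'/\operatorname{rk}\mathcal V$ tends to $\tau$. By (5.1),

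$$r\delta L+\frac{\sum_a(m_a+1)}{d+1}\,\kappa\ \succeq\ \tau\Big(c_1(\mathcal B)+r\delta L+\frac r{d+1}\,\kappa\Big).$$

Now let $\nu\to\infty$, so that $\delta\to0$. The coefficient of $\kappa$ in the statement is positive, which gives the last assertion. ∎

## 6. Hyperbolicity

### 6.1. The criterion

**Theorem 6.1.** *Assume that $(X,X^0)$ is large at a point and that $(X,D)$ carries a logarithmic $F$-isocrystal with big Newton divisor. Then $K_X+D$ is big.*

*Proof.* Combine Theorems 4.4 and 5.3. ∎

### 6.2. Large local systems

We use the following results on lisse $\overline{\mathbb Q}_\ell$-sheaves over finite fields.

**Theorem 6.2.**

1. ([De1, 1.3.4], [Laf, VII.6–7], [De2].) *On a normal variety, an irreducible lisse sheaf has a constant twist whose determinant has finite order. For this twist, the characteristic polynomials of Frobenius have coefficients in one number field. Their roots are units away from $p$, and all their complex absolute values are $1$.*
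2. ([De1, 3.4.1].) *A pure lisse sheaf on a normal variety is geometrically semisimple.*
3. ([Abe] for curves; [Ked2, Theorems 0.1.1 and 0.1.2] in general.) *Let $\mathcal L$ be a lisse sheaf with algebraic Frobenius eigenvalues on a smooth variety. For every embedding $\overline{\mathbb Q}\to\overline{\mathbb Q}_p$, there is an overconvergent $F$-isocrystal with the same characteristic polynomials of Frobenius. If $\mathcal L$ is irreducible with determinant of finite order, so is this companion.*

Let $\mathcal L$ have algebraic Frobenius eigenvalues, and let $v$ be a $p$-adic valuation of $\overline{\mathbb Q}$. For a closed point $y$, let $N_v(y)$ be the polygon with slopes $v(\alpha)/\deg y$, where $\alpha$ runs over the eigenvalues at $y$. Up to normalization, it is the Newton polygon of the corresponding companion.

We will use the following observation. The Newton polygon of a direct sum of $F$-isocrystals is generic at a point if and only if that of each summand is. Indeed, the sum of the squares of the slopes is additive, and it decreases strictly when a polygon rises.

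The argument of the next lemma appears in work of Koshikawa [Kos] and Tsuzuki [Tsu].

**Lemma 6.3.** *Let $\mathcal L$ be a pure lisse sheaf with algebraic Frobenius eigenvalues on a smooth projective curve over a finite field. If every $N_v$ is constant, then $\mathcal L$ has finite geometric monodromy.*

*Proof.* By Theorem 6.2(1)–(2) and the observation above, we may assume that $\mathcal L$ is irreducible with determinant of finite order.

Each companion is then an irreducible convergent $F$-isocrystal with constant Newton polygon. Constancy gives a slope filtration by subobjects [Ked1, Corollary 4.2], so the companion has a single slope. This slope is $0$, because the determinant has finite order.

All Frobenius eigenvalues are therefore algebraic integers with all absolute values $1$. They are roots of unity, and their degrees are bounded, so their orders are bounded. By Chebotarev's theorem, a fixed power of every element of the monodromy group is unipotent. The Zariski closure of this group is reductive, so it is finite. ∎

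**Theorem 6.4.** *Under the hypotheses of Theorem 1, every closed subvariety $V\subset S_{\overline{\mathbb F}}$ is of general type.*

*Proof.* Twisting the summands of $\mathcal L$ does not change its geometric monodromy. So we may assume that $\mathcal L$ is pure, with characteristic polynomials over a number field. There are then only finitely many distinct functions $N_v$.

Let $\dim V\ge1$, and let $X\to V$ be a birational morphism with $X$ normal and projective. Choose an alteration $Y\to X$ with $Y$ smooth and projective [dJ]. After enlarging $\mathbb F$, all these objects are defined over $\mathbb F$.

On $X^{\rm sm}$ and on $Y$, take the direct sum of one companion for each function $N_v$. Forget the coefficient fields and extend scalars to $\overline{\mathbb F}$. We obtain convergent $F$-isocrystals $E_X$ and $E_Y$. In both cases, the closed points of the Newton locus are those where some $N_v$ differs from its generic value. Hence, over $X^{\rm sm}$, the Newton locus of $Y$ is the preimage of that of $X$.

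By largeness and Lemma 6.3, the Newton polygon of $E_Y$ is nonconstant on every curve not contracted in $V$. By Theorem 3.7, the Newton divisor of $Y$ is big. Its pushforward to $X$ is big and is supported on the Newton divisor of $E_X$. So the latter is big.

Finally, let $\Gamma$ be the geometric monodromy group of $\mathcal L$ on $X$. Let $x$ be a smooth point at which $X\to V$ is an isomorphism. No curve through $x$ is contracted, so $(X,X)$ is large at a point. Theorem 6.1, with $D=0$, shows that $K_X$ is big. ∎

Suppose that $\mathcal L=R^jf_*\overline{\mathbb Q}_\ell$ for a smooth projective family $f$. Then $\mathcal L$ is pure with rational characteristic polynomials. Relative crystalline cohomology is a convergent $F$-isocrystal [Mor, Appendix], and it is a companion of $\mathcal L$ by [KM]. In this case the proof uses Theorem 6.2(3) only for curves.

### 6.3. Families

In this subsection $k=\overline{\mathbb F}_p$, and $f:Y\to S$ is a smooth projective family over a smooth projective variety.

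**Corollary 6.5.** *If the Newton divisor $\Delta$ of the $j$-th relative crystalline cohomology is big, then $S$ is of general type. So is every subvariety not contained in a certain proper closed subset of $S$.*

*Proof.* Write $\Delta\sim_{\mathbb Q}H+G$ with $H$ ample and $G$ effective, and put $Z=\operatorname{Supp}(\Delta+G)$. Let $X$ be a normal projective model mapping to a subvariety not contained in $Z$. The pullback of $\Delta$ to $X$ is big and is supported on the Newton divisor of $X$.

A curve not contained in $Z$ meets $\Delta$, so its Newton polygon is nonconstant. The sheaf $R^jf_*\mathbb Q_\ell$ then has infinite geometric monodromy on it. Otherwise the sheaf would become geometrically constant on a finite cover, and the Newton polygon would be constant by [KM]. Hence $(X,X)$ is large at a point, and Theorem 6.1 applies. ∎

**Corollary 6.6.** *Suppose that the fibres of $f$ are connected of dimension $j\ge2$, with trivial canonical bundle and $H^{j-1}(\mathcal O)=0$. If some fibre has finite Artin–Mazur height and $f_*\omega_{Y/S}$ is big, then $S$ is of general type.*

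*Proof.* The vanishing of $H^{j-1}(\mathcal O)$ makes the Artin–Mazur functor a one-dimensional formal group over $S$, with Lie algebra $(f_*\omega_{Y/S})^{-1}$ [AM]. Let $h<\infty$ be its generic height. The leading coefficient of multiplication by $p$ is a nonzero section of $(f_*\omega_{Y/S})^{p^h-1}$. It vanishes exactly where the height exceeds $h$.

The part of $H^j_{\rm crys}$ of slope less than $1$ has dimension equal to the height when the height is finite, and is zero otherwise [AM]. So the zero divisor of this section is supported on $\Delta$. Thus $\Delta$ is big, and Corollary 6.5 applies. ∎

### 6.4. The Siegel variety

Let $k$ be any algebraically closed field of characteristic $p$. Let $\mathcal A^{\rm tor}$ be a smooth projective toroidal compactification of $\mathcal A_{g,N}$. Its Hodge line bundle $\omega$ is the pullback of an ample class on the minimal compactification [FC].

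The Dieudonné crystal of the universal abelian scheme extends to a locally free logarithmic Dieudonné crystal on $\mathcal A^{\rm tor}$ ([FC], [MP, §1.3]). The cokernel of its Frobenius is the $p$-Frobenius pullback of the Hodge bundle.

**Theorem 6.7.** *Every closed subvariety $V\subset\mathcal A_{g,N}$ of generic $p$-rank at least $g-1$ is of log general type.*

*Proof.* Take $(X,X^0,D)$ as in §1.3. We may assume that $X$ maps to $\mathcal A^{\rm tor}$. The Dieudonné crystal gives a logarithmic $F$-isocrystal on $(X,D)$, together with a lattice $M$. The class $\lambda(M)$ is a positive multiple of $\omega$, so it is big.

Over $K^{\rm perf}$, the lattice $M$ is the sum of its étale, multiplicative and local-local parts. The last part is zero or has rank $2$, and the square of Frobenius maps it onto $p$ times itself. Hence $M$ is split for a suitable power of Frobenius. By Proposition 3.6, $\omega\sim_{\mathbb Q}G$ on $X$, with $G$ effective and supported on $\Delta$. So $\Delta$ is big.

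Let $\Gamma$ be the monodromy group of the $\ell$-adic Tate module. It is tame along $D$, because the reduction there is semi-abelian. Choose a smooth point $x\in X^0$ outside the Newton locus, at which the map to $\mathcal A_{g,N}$ is quasi-finite. A complete curve $C\subset X$ through $x$ satisfies $\omega\cdot C>0$, so it meets $G$.

Suppose that $C\cap X^0$ had finite monodromy. After a finite extension of $k(C)$, all $\ell$-power torsion would be rational. By the Lang–Néron theorem, the abelian variety would then be isogenous to a constant one. It would have good reduction everywhere, and all its fibres would be isogenous. So $C$ would lie in $X^0$ and have constant Newton polygon. This contradicts the fact that $C$ passes through $x$ and meets $G$.

Hence $(X,X^0)$ is large at a point, and Theorem 6.1 applies. ∎

**Remark 6.8.** For $g\ge2$, the locus of $p$-rank at most $g-2$ has codimension $2$ [NO]. It is covered by complete rational curves, by a generalization of Moret-Bailly's construction [BPZ, Theorem 6.4]. By Theorem 6.7, it is therefore exactly the union of the positive-dimensional subvarieties of $\mathcal A_{g,N}$, singular ones included, that are not of log general type.
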